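\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]
\newtheorem{problem}{Problem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Uniqueness of anisotropic catenoids and\\ Delaunay hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two classical theorems deduce the rotational symmetry of a complete hypersurface from its behavior at infinity. The first is due to Schoen, the second to Korevaar, Kusner and Solomon.

\begin{thm} {\rm (\cite{S})} A complete connected minimal hypersurface in $\R^{n+1}$ which is regular at infinity and has two ends is a catenoid.
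\label{schoen}
\end{thm}

\begin{thm} {\rm (\cite{KKS})} A connected properly embedded surface of nonzero constant mean curvature which lies in a solid cylinder of $\R^3$ is a sphere, a cylinder or a Delaunay unduloid.
\label{kks}
\end{thm}

We ask what becomes of these results when area is replaced by an anisotropic energy $\int_M\Phi(\nu)$. Here $M$ bounds an open set $E\subset\R^{n+1}$, $n\ge2$, with outer normal $\nu$, and $\Phi$ is the support function of a convex body, the Wulff shape. A $C^1$ hypersurface $M$ has $\Phi$-mean curvature $H$ if
\begin{equation}
\int_M\big[\Phi(\nu)\tr DZ-\nu\cdot DZ\,D\Phi(\nu)\big]=\int_MH\,Z\cdot\nu
\label{weak}
\end{equation}
for every $C^1$ vector field $Z$ whose support meets $M$ in a compact set. Where everything is smooth, $H=\dv_MD\Phi(\nu)$.

He, Li, Ma and Ge \cite{HLMG} proved that a compact embedded hypersurface with constant $H$ is homothetic to the Wulff shape. Much less is known in the noncompact case. G\'alvez, Mira and Tassi \cite{GMT} treated properly embedded surfaces of finite topology with at most one end, assuming that the Wulff shape has three independent planes of symmetry. Examples with two ends, the anisotropic catenoids and unduloids, were constructed by Koiso and Palmer \cite{KP1,KP2} when the horizontal sections of the Wulff shape are homothetic. This is our setting.

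Write $(x,z)\in\R^n\times\R$ and $\nu=(\nu',\nu_{n+1})$. The symbols $\nabla$ and $\dv$ refer to $x$ alone. By a \emph{smooth norm} we mean a positively $1$-homogeneous function which, away from the origin, is positive and smooth, and whose square has positive definite Hessian there. It need not be even.

\medskip
\noindent{\bf Condition P.} $\Phi(\nu)=G(F(\nu'),\nu_{n+1})$, where $F$ is a smooth norm on $\R^n$, and $G(w,q)$ is a smooth norm on $\R^2$ which is even in $w$.
\medskip

We assume Condition P throughout. Let $F^\circ$ be the dual norm of $F$. We call $\{F^\circ(x-x_0)<r\}$ a \emph{Wulff ball} and its boundary a \emph{Wulff sphere}. Set
$$
g(t)=G(1,t),\qquad \lambda(t)=g(t)-tg'(t)>0 .
$$
The hypersurface
\begin{equation}
\{(x,z)\ |\ F^\circ(x-x_0)=r(z),\ z\in J\}
\label{rev}
\end{equation}
has $\Phi$-mean curvature $H$ exactly when
\begin{equation}
\frac{(n-1)\lambda(-r')}{r}-g''(-r')\,r''=H ,
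\label{ode}
\end{equation}
and then
\begin{equation}
\big(r^{n-1}\lambda(-r')\big)'=Hr^{n-1}r' .
\label{first}
\end{equation}
The maximal solution with $H=0$, $r(0)=1$, $r'(0)=0$ gives the \emph{$\Phi$-catenoid}. For constant $H>0$, the constant and the nonconstant periodic solutions give the \emph{$\Phi$-cylinder} and the \emph{$\Phi$-unduloids}.

\begin{question}
Are these hypersurfaces characterized as in Theorems \ref{schoen} and \ref{kks}?
\label{q1}
\end{question}

Both classical proofs use Alexandrov's moving planes. For a general $F$, no reflection in a vertical hyperplane preserves the equation, so that method cannot start. Symmetrization of the horizontal sections does apply to minimizers; see Baer \cite{B}. But our hypersurfaces are only stationary, and they have infinite energy. We know of no earlier answer to Question \ref{q1} for general $F$, even when $n=2$.

We show that the answer is yes in every dimension, with no assumption on the topology. In analogy with \cite{S}, say that $M$ has \emph{two regular ends} if, outside a compact set, it consists of two graphs $z=u_\pm(x)$ over the exterior of a ball, with $u_-<u_+$ and
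\begin{equation}
\pm\nabla u_\pm=a_\pm(F^\circ)^{1-n}\nabla F^\circ+o(|x|^{1-n})
\label{ends}
\end{equation}
for some real numbers $a_\pm$. We take for $E$ the side of $M$ which does not contain the region between the two graphs. Our main results are the following.

\begin{thm}
Let $M$ be a connected properly embedded $C^1$ hypersurface in $\R^{n+1}$ with zero $\Phi$-mean curvature and two regular ends. Then $M$ is the $\Phi$-catenoid, up to translation and dilation.
\label{main1}
\end{thm}

\begin{thm}
Let $M=\partial E$ be a connected properly embedded $C^1$ hypersurface in $\R^{n+1}$, with $E$ contained in a solid cylinder $\{|x|<R\}$. Suppose that its $\Phi$-mean curvature is $H(z)$, where $H\in C^\infty(\R)$ and $H'$ is bounded. Then $M$ is the closure of a hypersurface of the form (\ref{rev}).

If $H$ is constant, then $M$ is a homothetic copy of the boundary of the Wulff shape, a $\Phi$-cylinder, or a $\Phi$-unduloid.
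\label{main2}
\end{thm}

\begin{rem}
Theorem \ref{main2} assumes no periodicity and no bound on curvature or area. It allows $H$ to be an affine function of $z$, which corresponds to gravity.
\end{rem}

\begin{rem}
Unless $F^2$ is quadratic, $\Phi$ is only $C^{1,1}$ at the two poles. So one cannot expect solutions to be $C^2$ where the tangent plane is horizontal, and it matters that the theorems cover $C^1$ hypersurfaces.
\end{rem}

Here is the idea. We compare only points of equal height, where $H$ has equal values. In each section $\Omega_z=\{x\,|\,(x,z)\in E\}$ we solve the torsion problem for $F$. This gives a divergence free field $Y$, which is constant when $\Omega_z$ is a Wulff ball. With $\theta$ the outer normal of $\Omega_z$, consider
\begin{equation}
B(z)=\int_{\partial\Omega_z}\frac{\partial\Phi}{\partial\nu_{n+1}}(\nu)\ Y\cdot\theta .
\label{B}
\end{equation}
Since $Y$ has zero flux, $H(z)$ drops out of $B'$, and what remains turns out to be nonnegative. It vanishes only for hypersurfaces of the form (\ref{rev}). On a regular end $B$ tends to zero. In a cylinder nothing is known at infinity, but there $B'$ controls $B^2$, and this forces $B\equiv0$.

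For Euclidean $F$, the field $Y$ was used by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} to prove symmetry of vortex patches. The function $w^2$ of Section 2 is Weinberger's \cite{W}; for its anisotropic version see \cite{WX}, and compare \cite{CS}.

Section 2 contains the estimates on a single section. Monotonicity is proved in Section 3 and the case of equality is treated in Section 4. Sections 5 and 6 prove the two theorems. We do not settle the case of integrands which fail Condition P; see Section 7.

\section{Estimates on one section}

The letters $c,C$ denote positive constants depending on $n,F,G$, and $C_R$ may also depend on $R$. By homogeneity $G_w(w,q)=\lambda(t)$ and $G_q(w,q)=g'(t)$, where $w>0$ and $t=q/w$. The Hessian of $G$ is $(w^2+q^2)^{-3/2}(q,-w)\otimes(q,-w)$ times a function lying between two positive constants. Integrating $G_{ww}$ from $w=0$, where $G_w=0$, we find
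\begin{equation}
c\le\lambda(t)\sqrt{1+t^2}\le C,\qquad 0<g''\le C\lambda^3,\qquad \lambda'=-tg''.
\label{G}
\end{equation}

Let $a=\nabla(F^2/2)$. This map is Lipschitz, strongly monotone, and smooth away from the origin. The \emph{torsion function} of a bounded open set $\Omega\subset\R^n$ is the solution $v\in H^1_0(\Omega)$ of
$$
\dv a(\nabla v)=n .
$$
It minimizes $\int(F(\nabla v)^2/2+nv)$. For a Wulff ball, $v=(F^\circ(x-x_0)^2-r^2)/2$ and $a(\nabla v)=x-x_0$.

In this section $\Omega\subset\{|x|<R\}$ has smooth boundary; it need not be connected. Then $v\in C^{1,\alpha}(\overline\Omega)$ by \cite{L}. Comparison with Wulff balls shows that $-C_R\le v<0$ in $\Omega$ and $\nabla v\ne0$ on $\partial\Omega$. Hence $v$ is smooth near $\partial\Omega$, and difference quotients give $v\in W^{2,2}(\Omega)$. Put
$$
X=a(\nabla v),\qquad Y=X-x,\qquad w=\sqrt{F(\nabla v)^2-2v}.
$$
Thus $\dv Y=0$, $|X|\le Cw$, and $w>0$ on $\overline\Omega$. Moreover $X\cdot\theta>0$ on $\partial\Omega$, and
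\begin{equation}
\int_{\partial\Omega}X\cdot\theta=n|\Omega|,\qquad \int_\Omega w^2=(n+2)\int_\Omega|v|\le C_R .
\label{basic}
\end{equation}
Since $\nabla X=0$ a.e.\ on $\{X=0\}$ while $\dv X=n$, we have $\nabla v\neq0$ a.e. So the matrix $A=Da(\nabla v)$ is defined a.e. It is symmetric, bounded and uniformly positive, and $A\nabla v=X$. Let $L=\dv(A\nabla\,\cdot\,)$.

\begin{lem}
We have $A\nabla w=(\nabla Y)X/w$, so that $|\nabla w|\le C|\nabla Y|$. In the weak sense,
$$
Lw\ge c\,\frac{|\nabla Y|^2}{w}.
$$
\label{sub}
\end{lem}

\begin{proof}
Let $P=\nabla Y=A\nabla^2v-I$. Then
$$
\tfrac12A\nabla(w^2)=A\nabla^2v\,X-A\nabla v=PX,
$$
which is the first assertion. Since $\tr P=\dv Y=0$,
$$
\tfrac12L(w^2)=\dv(PX)=\tr(P\,\nabla X)=\tr P^2 .
$$
This holds in distributions, as one sees by mollifying $Y$. Testing with $\varphi/w$ in place of $\varphi$ gives
$$
Lw=\frac{\tr P^2-A\nabla w\cdot\nabla w}{w}.
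$$
The matrix $P$ is trace free, and it is self-adjoint for the inner product given by $A^{-1}$. So the square of each of its eigenvalues is at most $\frac{n-1}n\tr P^2$. Also $A^{-1}X\cdot X=F(\nabla v)^2\le w^2$. Therefore
$$
A\nabla w\cdot\nabla w=\frac{A^{-1}PX\cdot PX}{w^2}\le\frac{n-1}{n}\tr P^2 .
$$
Since $\tr P^2\ge c|P|^2$, the lemma follows.
\end{proof}

Now let $q\in H^1(\Omega)$ solve $Lq=0$ and be smooth near $\partial\Omega$. It is bounded, by the maximum principle. In $\Omega$ define
$$
t=q/w,\qquad \lambda=G_w(w,q),\qquad \zeta=G_q(w,q),
$$
and set
$$
\cD=\int_\Omega\Big(\frac{\lambda|\nabla Y|^2}{w}+\frac{w|\nabla\zeta|^2}{\lambda^3}\Big),\qquad
N=\int_\Omega\big(|\nabla\zeta|+|\nabla(\lambda^2Y)|\big).
$$
It is essential that the constants in the next lemma do not depend on $q$ or on the shape of $\Omega$.

\begin{lem} We have
\begin{equation}
\int_{\partial\Omega}\theta\cdot A(\lambda\nabla w+\zeta\nabla q)\ge c\,\cD ,
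\label{flux}
\end{equation}
\begin{equation}
\Big|\int_{\partial\Omega}\zeta\,Y\cdot\theta\Big|+N\le C_R\,\cD^{1/2}\big(1+|\partial\Omega|+\cD\big)^{1/2}.
\label{ric}
\end{equation}
\label{slice}
\end{lem}

\begin{proof}
Observe that $\nabla\zeta=g''(t)(\nabla q-t\nabla w)/w$ and $\nabla\lambda=-t\nabla\zeta$. Multiply the inequality of Lemma \ref{sub} by $\lambda>0$, multiply $Lq=0$ by $\zeta$, and integrate by parts. The left side of (\ref{flux}) is then at least
$$
\int_\Omega\Big(c\,\frac{\lambda|\nabla Y|^2}{w}+A(\nabla q-t\nabla w)\cdot\nabla\zeta\Big)
=\int_\Omega\Big(c\,\frac{\lambda|\nabla Y|^2}{w}+\frac{w}{g''(t)}A\nabla\zeta\cdot\nabla\zeta\Big).
$$
By (\ref{G}) this proves (\ref{flux}).

Next we estimate $S=\int_\Omega\lambda^3/w$. Apply the divergence theorem to $\lambda^3X/w$. Since $|X|\le Cw$, $|\nabla w|\le C|\nabla Y|$, $\lambda\le C$ and $\lambda|\nabla\lambda|\le C|\nabla\zeta|$, we obtain
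$$
nS\le C|\partial\Omega|+C\int_\Omega\Big(\frac{\lambda^3|\nabla Y|}{w}+\lambda|\nabla\zeta|\Big)
\le C|\partial\Omega|+C\sqrt{S\cD}.
$$
Hence $S\le C(|\partial\Omega|+\cD)$.

Finally $\int_{\partial\Omega}\zeta\,Y\cdot\theta=\int_\Omega Y\cdot\nabla\zeta$, and $|Y|\le Cw+R$. So the left side of (\ref{ric}) is at most
$$
C_R\int_\Omega\big((1+w)|\nabla\zeta|+\lambda^2|\nabla Y|\big)\le C_R\,\cD^{1/2}\Big(S+\int_\Omega w\Big)^{1/2},
$$
and (\ref{ric}) follows from (\ref{basic}).
\end{proof}

\section{A monotonicity formula}

In this section and the next, $I$ is an open interval and $M$ is the boundary in $\R^n\times I$ of an open set $E$ which lies on one side of it. We assume that the sections $\Omega_z$ are bounded, uniformly for $z$ in compact subsets of $I$. A point of $M$ is \emph{critical} if $\nu'=0$ there, and \emph{regular} otherwise. On $M$ we write
$$
D\Phi(\nu)=(\xi,\zeta).
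$$
The function $\zeta$ is continuous. At regular points it lies strictly between the two values $G_q(0,\pm1)$ which it takes at critical points. Let $v(\cdot,z)$ be the torsion function of $\Omega_z$.

We first treat smooth hypersurfaces, with no condition on their curvature.

\begin{lem}
Let $M$ be smooth, and let $z$ range in an interval of regular values of the height. Then $q=\partial_zv$ exists, lies in $H^1(\Omega_z)$, is smooth near $\partial\Omega_z$, and satisfies $Lq=0$. Near $M$, the field $Y$ is $C^1$ in $(x,z)$ up to $M$, with $\partial_zY=A\nabla q$. On $M$, the vector $(\nabla v,q)$ is a positive multiple of $\nu$.
\label{diff}
\end{lem}

\begin{proof}
Pull back $v(\cdot,z)$ to a fixed domain by diffeomorphisms depending smoothly on $z$. The resulting functions $\tilde v_z$ solve equations $\dv\tilde a(x,z,\nabla\tilde v_z)=f(x,z)$ with $f$ smooth. Here $\tilde a(x,z,p)$ is $1$-homogeneous, Lipschitz and strongly monotone in $p$, and smooth for $p\ne0$. Subtracting two such equations shows that $z\mapsto\tilde v_z$ is Lipschitz into $H^1_0$.

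The difference quotients in $z$ solve linear uniformly elliptic equations. Their right sides converge in $H^{-1}$. Their coefficients are bounded, and converge in measure because $\nabla\tilde v_z\ne0$ a.e. So the quotients converge in $H^1_0$. For the same reason the derivative is continuous in $z$.

The $C^{1,\alpha}$ bounds and the lower bound for $|\nabla v|$ on the boundary are locally uniform in $z$. So there is a fixed collar of the boundary in which the equations are smooth, and by Schauder estimates the convergence and the continuity hold there in every $C^k$. Return to the original variables, using $v\in W^{2,2}$. Interior difference quotients give $Lq=0$. The last assertion holds because $v=0$ on $M$ and $v<0$ in $E$.
\end{proof}

From now on $\cD(z)$ and $N(z)$ are formed with this $q$. On $\partial\Omega_z$ we have $w=F(\nabla v)$. So the function $\zeta$ of Section 2 agrees there with the present one, and $\xi=\lambda X/w$.

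\begin{lem}
Let $M$ be smooth, with only nondegenerate critical points, and let $H_M$ be its $\Phi$-mean curvature at regular points. At regular values, the function (\ref{B}) satisfies
\begin{equation}
B'(z)\ge\int_{\partial\Omega_z}H_M\,Y\cdot\theta+c\,\cD(z).
\label{mono}
\end{equation}
Moreover $B$ extends continuously across the critical values.
\label{smooth}
\end{lem}

\begin{proof}
For this computation, extend $(\xi,\zeta)$ off $M$ as $D\Phi(D\varphi)$, where $\varphi$ is a smooth defining function of $E$. Then $H_M=\dv\xi+\partial_z\zeta$. The boundary of $\Omega_z$ moves with normal velocity $V=-\nu_{n+1}/|\nu'|$. Since $\dv Y=0$,
$$
B'=\int_{\partial\Omega_z}\big(\partial_z\zeta\ Y\cdot\theta+\zeta\,\partial_zY\cdot\theta+V\,Y\cdot\nabla\zeta\big).
$$
As $D^2\Phi(\nu)\nu=0$, every derivative of $(\xi,\zeta)$ is orthogonal to $\nu$ on $M$. Hence $V\,Y\cdot\nabla\zeta=\theta\cdot(\nabla\xi)Y$. The field
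$$
(\dv\xi)Y+(\nabla Y)\xi-(\nabla\xi)Y
$$
is the divergence of the skew matrix $Y\otimes\xi-\xi\otimes Y$, so its flux through the closed hypersurface $\partial\Omega_z$ is zero. Therefore
$$
B'=\int_{\partial\Omega_z}H_M\,Y\cdot\theta+\int_{\partial\Omega_z}\theta\cdot\big((\nabla Y)\xi+\zeta\,\partial_zY\big).
$$
Here $(\nabla Y)\xi=\lambda A\nabla w$ by Lemma \ref{sub}, and $\partial_zY=A\nabla q$. So (\ref{mono}) follows from (\ref{flux}).

Let $z_0$ be a critical value, and extend the torsion functions by zero. Any weak $H^1$ limit of $v(\cdot,z)$ as $z\to z_0$ vanishes a.e.\ outside $\Omega_{z_0}$. It lies in $H^1_0(\Omega_{z_0})$, since $\partial\Omega_{z_0}$ is smooth except at finitely many points, and points have zero capacity. On the other hand, each function in $C_c^\infty(\Omega_{z_0})$ is admissible in $\Omega_z$ for $z$ near $z_0$. So the limit is the minimizer $v(\cdot,z_0)$, the energies converge, and by uniform convexity the convergence is strong.

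It follows that for smooth $\psi(x,z)$ the quantity $\int_{\partial\Omega_z}\psi\,Y\cdot\theta=\int_{\Omega_z}Y\cdot\nabla\psi$ has a limit as $z\to z_0$. By (\ref{basic}), if $\Omega_z\subset\{|x|<R\}$ then
\begin{equation}
\int_{\partial\Omega_z}|Y\cdot\theta|\le n|\Omega_z|+R\,|\partial\Omega_z| .
\label{L1}
\end{equation}
This is bounded near a nondegenerate critical level. Approximating $\zeta$ uniformly by such $\psi$, we see that $B$ has a limit at $z_0$.
\end{proof}

The next lemma will control the error made in smoothing a weak solution.

\begin{lem}
Let $M$ be smooth and let $\Omega_z\subset\{|x|<R\}$ for $z$ in a bounded interval $J$. Let $U'\Subset U$ be balls in $\R^n$. Suppose that in $U\times J$ the set $E$ is $\{z<u(x)\}$ or $\{z>u(x)\}$, with $u:U\to J$ smooth. Then
$$
\int_{U'\cap\{\nabla u\ne0\}}w(x,u(x))^2\,dx\le C_R .
$$
\label{L2}
\end{lem}

\begin{proof}
The two cases are alike; take $\{z<u\}$. Choose $\hat u\in C^\infty(\R^n)$ with $\hat u=u$ on $U'$, $\hat u\ge u$ on $U$, $\hat u\ge\sup J$ on $\{|x|<R\}\setminus U$, and $\hat u\le\inf J$ for $|x|\ge R+1$. For $z\in J$ the sets $\hat\Omega_z=\{\hat u>z\}$ contain $\Omega_z$ and decrease with $z$. Mark their torsion function and the related quantities with a hat. By comparison $\hat v\le v\le0$ in $\Omega_z$, so $w\le\hat w$ on the common boundary in $U'$.

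At a regular value of $\hat u$, Lemma \ref{diff} gives $\hat q=|\nabla\hat v|/|\nabla\hat u|$ on $\partial\hat\Omega_z$. It also gives $\int\hat X\cdot\nabla\hat q=\int\hat A\nabla\hat q\cdot\nabla\hat v=0$. Hence
$$
n\frac{d}{dz}\int_{\hat\Omega_z}\hat v=\int_{\hat\Omega_z}\hat q\,\dv\hat X=\int_{\partial\hat\Omega_z}\hat q\,\hat X\cdot\theta=\int_{\partial\hat\Omega_z}\frac{\hat w^2}{|\nabla\hat u|}.
$$
The function $z\mapsto\int\hat v$ is nondecreasing, with values in $[-C_R,0]$. So the integral of its derivative is at most $C_R$. Now use Sard's theorem and the coarea formula.
\end{proof}

We turn to weak solutions. Suppose that $M$ is $C^1$ and has $\Phi$-mean curvature $H(z)$, with $H$ smooth. Away from the poles $\Phi$ is smooth and elliptic, so $M$ is smooth near regular points. Near a critical point where $E=\{z<u(x)\}$, equation (\ref{weak}) reads
\begin{equation}
\cM u:=\dv b(\nabla u)=-H(u),\qquad b(p)=\nabla_p\big[\Phi(-p,1)\big].
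\label{graph}
\end{equation}
The case $E=\{z>u\}$ reduces to this one by $z\mapsto-z$, which preserves Condition P. The map $b$ vanishes at $0$ and is smooth elsewhere. On bounded sets it is Lipschitz and strongly monotone. Thus $u\in W^{2,2}_{loc}$.

We do not know that the critical values of $M$ have measure zero, so we approximate. Let $I_j$ be compact intervals exhausting $I$. Mollify the local graph functions near the critical set, using a partition of unity, and then perturb them slightly to make their critical points nondegenerate. This moves points only vertically, and only within distance $1/j$ of the critical set. We obtain hypersurfaces $M_j=\partial E_j$ to which Lemma \ref{smooth} applies over $I_j$, and whose graph functions $u_j$ converge to $u$ in $C^1$ and in $W^{2,2}$. A subscript $j$ marks quantities belonging to $M_j$.

\begin{prop}
Along a subsequence, $B_j$ converges pointwise on $I$ to a nondecreasing function $\beta$, and $\beta=B$ at the regular values of $M$. Let $[z_1,z_2]\subset I$, and suppose that $\Omega_z\subset\{|x|<R\}$ for $z$ in a neighborhood of this interval. Put $\delta=\beta(z_2)-\beta(z_1)$ and
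$$
\ell=z_2-z_1+{\rm Area}\big(M\cap\{z_1\le z\le z_2\}\big).
$$
Then
\begin{equation}
\int_{z_1}^{z_2}|\beta|\le C_R\,\ell,
\label{p1}
\end{equation}
\begin{equation}
\int_{z_1}^{z_2}|\beta|+\limsup_{j\to\infty}\int_{z_1}^{z_2}N_j\le C_R\,\delta^{1/2}(\ell+\delta)^{1/2}.
\label{p2}
\end{equation}
\label{monotone}
\end{prop}

\begin{proof}
First, $\cM u_j\to\cM u$ in $L^2$. Indeed, $Db(\nabla u_j)\to Db(\nabla u)$ boundedly where $\nabla u\ne0$, while $\nabla^2u$ and $\cM u$ vanish a.e.\ where $\nabla u=0$. Over a compact interval of heights, $H_{M_j}-H(z)$ is therefore supported in finitely many fixed graph patches, and tends to zero in $L^2$.

Since $Y_j$ has zero flux, the first term on the right of (\ref{mono}) equals
$$
e_j(z)=\int_{\partial\Omega_{j,z}}\big(H_{M_j}-H(z)\big)Y_j\cdot\theta .
$$
By Lemma \ref{L2}, $Y_j$ is bounded in $L^2$ on the patches. The coarea formula and the Schwarz inequality give $e_j\to0$ in $L^1_{loc}(I)$. By Lemma \ref{smooth},
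$$
B_j(z_2)-B_j(z_1)\ge\int_{z_1}^{z_2}e_j+c\int_{z_1}^{z_2}\cD_j .
$$
So $B_j$ differs from a nondecreasing function by a term which tends to zero locally uniformly.

By the coarea formula, $\limsup\int_{z_1}^{z_2}(1+|\partial\Omega_{j,z}|)\,dz\le\ell$. Hence (\ref{L1}) gives $\limsup\int_{z_1}^{z_2}|B_j|\le C_R\ell$. It follows that the $B_j$ are locally uniformly bounded, and Helly's theorem provides $\beta$, which satisfies (\ref{p1}). Also $\limsup\int_{z_1}^{z_2}\cD_j\le C\delta$. Integrating (\ref{ric}) and using the Schwarz inequality, we obtain (\ref{p2}). Finally, near a regular level of $M$ we have $M_j=M$ for large $j$.
\end{proof}

\section{The case of equality}

We will use the strong maximum principle and the Hopf Lemma for $\cM$ in the following form. Fix one of the two signs. Let $u$ be $C^1$ on a closed ball, with
$$
\pm(u-z_0)\ge0,\qquad u\not\equiv z_0,\qquad \pm\cM u\le k|u-z_0|
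$$
for some constant $k\ge0$. Then $u\ne z_0$ inside the ball, and $\nabla u\ne0$ at every boundary point where $u=z_0$. The usual proof applies: the weak comparison principle holds since $b$ is monotone, and the usual barrier has nonzero gradient, so $\cM$ acts on it as a uniformly elliptic operator.

\begin{prop}
In the situation of Proposition \ref{monotone}, suppose that $M$ is connected and $\beta$ is constant. Then $M$ is the closure in $\R^n\times I$ of a hypersurface (\ref{rev}), where $J\subset I$ is an open interval and $r$ is a positive solution of (\ref{ode}). At any endpoint of $J$ which lies in $I$, $r$ tends to zero.
\label{rigid}
\end{prop}

\begin{proof}
By (\ref{p2}) we may pass to a subsequence for which $N_j(z)\to0$ for a.e.\ $z$. Call $z$ \emph{good} if this holds, if $z$ is a regular value of $M_j$ for all large $j$, and if the critical points of $M$ at height $z$ have zero $(n-1)$-dimensional measure. By the coarea formula, almost every $z$ is good.

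\medskip
\noindent\emph{Step 1. Good sections.} Let $z$ be good and let $\omega$ be a component of $\Omega_z$. Let $\Gamma$ be the set of regular points of $M$ in $\partial\omega$. It is not empty, since the boundary of a bounded open set has positive $(n-1)$-dimensional measure.

For large $j$, the set $\Omega_{j,z}$ contains any given compact subset of $\omega$, and agrees with $\omega$ near any given point of $\Gamma$. The functions $\zeta_j$ and $\lambda_j^2Y_j$ are bounded in $L^2$, and their gradients tend to zero in $L^1$. So along a further subsequence they converge to constants in $W^{1,1}$, locally in $\omega\cup\Gamma$. Their traces on $\Gamma$ converge to the same constants in $L^1_{loc}$.

The trace of $\zeta_j$ is $\zeta$. Thus $\zeta$ is constant on $\Gamma$, and so are $t$ and $\lambda>0$. Hence the traces $Y_j=w_j\nabla F(\theta)-x$ converge to a constant vector $-x_0$. It follows that $x-x_0$ is a nonnegative multiple of $\nabla F(\theta)$ at every point of $\Gamma$. Since $\nabla F^\circ(\nabla F(\theta))=\theta/F(\theta)$, the function $F^\circ(x-x_0)$ is locally constant on $\Gamma$. So $\Gamma$ is locally a piece of a Wulff sphere centered at $x_0$, with $\omega$ on its inner side.

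Because $\zeta$ is constant on $\Gamma$, no critical point is a limit of points of $\Gamma$. So $\Gamma$ is closed, and is a union of complete concentric Wulff spheres. The connected set $\omega$ lies inside each of them and touches each of them, so there is only one. The rest of $\partial\omega$ has zero $(n-1)$-dimensional measure, and cannot disconnect the enclosed ball. Thus $\omega$ is a Wulff ball with a null set removed.

\medskip
\noindent\emph{Step 2. The regular part of $M$.} Let $Q$ be a regular point. It is a limit of regular points $Q_k$ at good heights. Each $Q_k$ lies on a horizontal Wulff sphere in $M$ on which $\zeta=\zeta(Q_k)$. The radii are bounded below, since the sections have bounded curvature near $Q$. In the limit, $Q$ lies on a horizontal Wulff sphere in $M$ on which $\zeta=\zeta(Q)$. All points of this sphere are regular.

Near this sphere $M$ is a smooth family of connected sections. At good heights, and so by continuity at all heights, they are Wulff spheres on which $t$ is constant. Their support functions $x_0(z)\cdot\theta+r(z)F(\theta)$ depend smoothly on $z$, and the normal velocity is
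$$
x_0'\cdot\theta+r'F(\theta)=-\frac{\nu_{n+1}}{|\nu'|}=-tF(\theta).
$$
Since $F$ is not linear, $x_0'=0$ and $r'=-t$.

So every component $\Sigma$ of the set of regular points has the form (\ref{rev}). By Step 1, almost every point of the open solid
$$
T=\{F^\circ(x-x_0)<r(z),\ z\in J\}
$$
lies in $E$. As $E$ lies on one side of $M$, it follows that $T\subset E$. In particular, at good heights every component of $\Omega_z$ is exactly a Wulff ball.

\medskip
\noindent\emph{Step 3. Endpoints.} Fix such a $\Sigma$, and let $z_0\in I$ be an endpoint of $J$. The limit points of $\Sigma$ at height $z_0$ are critical, for otherwise $\Sigma$ would extend past $z_0$. So $|r'|\to\infty$, and $r$ tends monotonically to a finite limit $r_0$. We claim that $r_0=0$.

Suppose $r_0>0$, and let $\Gamma_0=\{F^\circ(x-x_0)=r_0\}$. After reversing $z$ if necessary, $E=\{z<u(x)\}$ near $\Gamma_0\times\{z_0\}$. Here $u$ solves (\ref{graph}) in a thin collar around $\Gamma_0$, and
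\begin{equation}
u=z_0,\qquad\nabla u=0\qquad\mbox{on }\Gamma_0 .
\label{cauchy}
\end{equation}
With this orientation $r'<0$ near $z_0$. There are two cases.

(i) $z_0$ is the upper endpoint. Then $u<z_0$ on the outer side of $\Gamma_0$. Since $T\subset E$, we have $u\ge z_0$ on the inner side. If $H(z_0)\le0$, then $-\cM u\le k|u-z_0|$, and the Hopf Lemma on the outer side contradicts (\ref{cauchy}). If $H(z_0)>0$, then $\cM u<0$ in a thinner collar. So $u$ is not constant on any ball there, and the Hopf Lemma on the inner side contradicts (\ref{cauchy}).

(ii) $z_0$ is the lower endpoint. Then $u>z_0$ on the inner side, and the Hopf Lemma there excludes $H(z_0)\ge0$. So we may assume that $\cM u>0$ in the collar. In particular $u$ has no local maximum in it. By the Hopf Lemma on the outer side, every point of $\Gamma_0$ is then a limit of outer points at which $u>z_0$.

Take any $m$ distinct points of $\Gamma_0$, and very near them outer points $x_1,\dots,x_m$ with $u(x_i)>z_0$. Wulff balls are strictly convex, so we may assume that the midpoint of any two of the $x_i$ lies inside $\Gamma_0$. Choose a good $z$ with $z_0<z<\min u(x_i)$. The component $\omega_i$ of $\Omega_z$ containing $x_i$ is a Wulff ball which does not meet $\Gamma_0$. Being convex, it contains no other $x_l$. So the $\omega_i$ are disjoint. None of them is compactly contained in the collar, since $u$ would have a local maximum in it. So their radii have a lower bound independent of $m$. For large $m$ this contradicts the boundedness of the sections.

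Thus $r_0=0$. Near the point $(x_0,z_0)$ the hypersurface $M$ is a graph, and $\Sigma$ covers all of it but that point. So the closure of $\Sigma$ is open and closed in $M$, and equals $M$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

We first show that $a_\pm>0$. Let $M_\rho=M\cap\{F^\circ(x)<\rho\}$, with $\rho$ large, and let $\xi_\pm$ be the values of $\xi$ on the two ends. The fluxes
$$
f_\pm=\int_{\{F^\circ=\rho\}}\xi_\pm\cdot\theta
$$
do not depend on $\rho$, because $\dv\xi_\pm=0$. We have
$$
\xi_\pm=\big(G_{ww}(0,\mp1)+o(1)\big)\,a(\pm\nabla u_\pm).
$$
Letting $\rho\to\infty$ and using (\ref{ends}), we see that $f_\pm$ has the sign of $a_\pm$, and vanishes if $a_\pm$ does.

In (\ref{weak}) take $Z=\chi(x)e_{n+1}$ and then $Z=\chi(x)ze_{n+1}$, where $\chi$ approximates the indicator function of $\{F^\circ<\rho\}$. The first choice gives $f_+=f_-=:f$. The second gives
$$
\int_{M_\rho}\xi\cdot\nu'=\int_{\{F^\circ=\rho\}}(u_+\xi_+-u_-\xi_-)\cdot\theta=f\cdot(u_+-u_-)(x_\rho)+o(1).
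$$
Here $x_\rho$ is any point with $F^\circ(x_\rho)=\rho$; by (\ref{ends}) the oscillation of $u_\pm$ on that Wulff sphere tends to zero. The integrand $\xi\cdot\nu'=\lambda F(\nu')$ is positive at regular points, so the left side is positive and nondecreasing in $\rho$. As $u_+>u_-$, we get $f>0$. Hence $a_\pm>0$.

Consequently, far out along rays, $u_+$ increases to a limit $h_+$ and $u_-$ decreases to a limit $h_-$. These are finite constants if $n\ge3$, and $h_\pm=\pm\infty$ if $n=2$. By the strong maximum principle, the height attains neither its supremum nor its infimum on $M$. So $M$ lies in $\R^n\times I$, where $I=(h_-,h_+)$. The sections of $E$ are bounded over compact subsets of $I$, and Proposition \ref{monotone} applies.

For $z$ close to $h_+$, the boundary of $\Omega_z$ is the level set $\{u_+=z\}$. By (\ref{ends}) it is regular and $x\cdot\theta>0$ on it. Also $F^\circ(x)=\rho(1+o(1))$ on it, for some $\rho=\rho(z)\to\infty$. Since $G$ is even in $w$, the function $\zeta=G_q(F(\nabla u_+),-1)$ is a smooth function of
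$$
F(\nabla u_+)^2=a_+^2\rho^{2-2n}(1+o(1)).
$$
So the oscillation of $\zeta$ on $\partial\Omega_z$ is $o(\rho^{2-2n})$. The functions $X\cdot\theta$ and $x\cdot\theta$ are positive, and both have integral $n|\Omega_z|=O(\rho^n)$. Therefore
$$
\beta(z)=B(z)=o(\rho^{2-n})\to0\qquad\mbox{as }z\to h_+ .
$$
The same holds as $z\to h_-$. Since $\beta$ is nondecreasing, $\beta\equiv0$.

Now apply Proposition \ref{rigid}. By (\ref{first}), $r^{n-1}\lambda(-r')$ is a positive constant. So $r$ cannot tend to zero, and $J=I$. Since $r\to\infty$ at both ends of $I$, it has a minimum. After a translation and a dilation, $r(0)=1$ and $r'(0)=0$. Thus $M$ is the $\Phi$-catenoid.
\hfill$\Box$

\section{Proof of Theorem \ref{main2}}

Here $I=\R$, and the constants may also depend on $R$, $H$ and $M$. We begin with an area bound.

\begin{lem}
For every $k\in\R$,
$$
{\rm Area}\big(M\cap\{k\le z\le k+1\}\big)\le C(1+|k|).
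$$
\label{area}
\end{lem}

\begin{proof}
By (\ref{G}), $\xi\cdot\nu'\ge c|\nu'|^2$. Let $\Lambda$ be the image of the measure $\xi\cdot\nu'\,d{\rm Area}$ under the height function. For $\psi\in C_c^\infty(\R)$, take $Z=\psi(z)e_{n+1}$ in (\ref{weak}). We get
$$
\int\psi'\,d\Lambda=\int_MH\psi\,\nu_{n+1}=\int(H\psi)'\,|\Omega_z|\,dz .
$$
So the distribution $\Lambda-H|\Omega_z|$ has the bounded derivative $-H'|\Omega_z|$. Hence $d\Lambda\le C(1+|z|)\,dz$.

Next take $Z=\psi(z)^2(x,0)$. This gives
$$
n\int_M\psi^2\Phi(\nu)=\int\psi^2\,d\Lambda+2\int_M\psi\psi'\zeta\ x\cdot\nu'+n\int\psi^2H\,|\Omega_z|\,dz .
$$
The middle term is at most $\int_M\psi^2\Phi(\nu)+C\int(\psi')^2d\Lambda$. Since $n\ge2$, the first of these can be absorbed on the left. Now let $\psi$ be a standard cutoff, equal to $1$ on $[k,k+1]$ and supported in $[k-1,k+2]$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}.}
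We claim that $\beta\equiv0$. Suppose that $\beta$ is positive somewhere. Then $\beta_k:=\beta(k)>0$ for all large integers $k$. By monotonicity, (\ref{p1}) and Lemma \ref{area},
$$
\beta_k\le\int_k^{k+1}\beta\le Ck .
$$
In particular $\beta_{k+1}-\beta_k\le Ck$. So (\ref{p2}) on $[k,k+1]$ gives
$$
\beta_k^2\le Ck\,(\beta_{k+1}-\beta_k).
$$
Thus $\beta_{k+1}\ge\beta_k(1+c\beta_k/k)$. Since $\beta_k/k$ is bounded,
$$
\frac1{\beta_k}-\frac1{\beta_{k+1}}\ge\frac{c/k}{1+c\beta_k/k}\ge\frac{c'}{k}
$$
with $c'>0$. The left sides have a finite sum and the right sides do not. So $\beta\le0$. The same argument with $k\to-\infty$ shows that $\beta\ge0$. The first assertion now follows from Proposition \ref{rigid}.

Let $H$ be constant. By (\ref{first}),
\begin{equation}
r^{n-1}\lambda(t)-\frac Hn\,r^n=m,\qquad t=-r',
\label{energy}
\end{equation}
for some constant $m$.

If $J$ has a finite endpoint, then $r\to0$ there, so $m=0$ and $\lambda=Hr/n$. In particular $H>0$. Equation (\ref{ode}) gives $d\zeta/dz=H/n$. So $D\Phi(\nu)=\frac Hn(x-x_0,z-z_1)$ on $M$ for some $z_1$, and $M$ is a homothetic copy of the boundary of the Wulff shape.

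If $J=\R$, then $r$ is bounded, so it is neither strictly convex nor strictly concave. By (\ref{ode}), $H\le0$ would give $r''>0$. Hence $H>0$. Similarly $m\le0$ would give $\lambda\le Hr/n$ and $r''<0$. Hence $m>0$. By (\ref{G}), the level set (\ref{energy}) is then compact in the half plane $\{(r,t)\,|\,r>0\}$. The left side of (\ref{energy}) has just one critical point. It is the maximum point, and it is the only equilibrium of (\ref{ode}). So the orbit is either this point or a closed curve. That is, $M$ is a $\Phi$-cylinder or a $\Phi$-unduloid.
\hfill$\Box$

\section{Open problems}

Embeddedness cannot be dropped from Theorem \ref{main2}, even for the area, as the immersed examples of Sterling and Wente \cite{SW} show. We do not know whether Condition P can be dropped. It enters through Lemma \ref{slice}, where a single norm $F$ has to serve for all slopes of $M$.

\begin{problem}
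Let $\Phi$ be any smooth elliptic integrand. Is a connected embedded hypersurface with zero $\Phi$-mean curvature, and with two graphical ends whose normals tend to $\pm e_{n+1}$, unique up to translation and dilation?
\end{problem}

\begin{problem}
For such $\Phi$, must a noncompact connected properly embedded hypersurface of constant $\Phi$-mean curvature in a solid cylinder be periodic?
\end{problem}

The last question concerns a single end. For the area in $\R^3$ it is answered in \cite{KKS}.

\begin{problem}
Under Condition P, does a properly embedded annular end of constant $\Phi$-mean curvature in a vertical solid cylinder converge to a $\Phi$-cylinder or a $\Phi$-unduloid?
\end{problem}

\end{document}
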